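\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\cs}{\ensuremath{C^{*}}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\UU}{\mathcal{U}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\labelenumi}{\textnormal{(\alph{enumi})}}

\begin{document}

\title[Local reflexivity and exactness]{Locally Reflexive Reduced Fell Bundle
$C^*$-Algebras Need Not Be Exact}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely generated torsion-free group $G$ such that the reduced
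cross-sectional algebra of every Fell bundle over $G$ with finite-dimensional
unit fibre is locally reflexive and not exact. In particular, $C^*_r(G)$ is a
separable simple unital \cs-algebra with these two properties. This gives a
negative answer to the question, left open by the work of Archbold--Batty,
Effros--Haagerup and Kirchberg, of whether local reflexivity implies exactness.
The reduced equivalence theorem carries the result over to Fell bundles over
groupoids.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our aim is to prove that a locally reflexive \cs-algebra need not be exact, and
that counterexamples occur among the reduced cross-sectional algebras of Fell
bundles, and even among reduced group \cs-algebras.

Sims and Williams \cite{SW} showed that the Morita equivalence attached to an
equivalence of Fell bundles descends from full to reduced cross-sectional
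algebras. So any Morita invariant property of a reduced algebra can be tested on
whichever equivalent bundle is most convenient. The most delicate such
properties are those which govern quotients, because reduced completions and
minimal tensor products do not always respect short exact sequences. There are
two basic ones. A \cs-algebra $A$ is \emph{exact} if the minimal tensor product
with $A$ preserves short exact sequences. It is \emph{locally reflexive} if every
finite-dimensional operator system in $A^{**}$ can be pushed back into $A$ by
completely positive contractions which converge weak$^*$ to the inclusion. Local
reflexivity guarantees that every quotient map defined on a subalgebra of $A$ is
locally split.

The result behind this paper is Kirchberg's theorem that exact \cs-algebras are
locally reflexive \cite{Kir1,Kir2}. In the language of Archbold and Batty
\cite{AB}, exactness is property $C'$, local reflexivity is property $C''$
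\cite{EH}, and Kirchberg's theorem says that $C'$ implies $C''$. Whether the
converse holds is a long-standing problem; see \cite[Chapters 9 and 10]{BO} and
\cite[Chapter 18]{Pis}. It is hard to look for a counterexample, since local
reflexivity passes to subalgebras and so cannot be obtained by enlarging a given
algebra.

To see how a counterexample can arise, consider a group $G$ and a state of
$D\otimes C^*_r(G)$, where $D$ is any \cs-algebra. Local reflexivity asks that
the state extend to $D\otimes C^*_r(G)^{**}$, normally in the second variable.
Write the state as a limit of vector states, and regard the vectors as functions
on $G$. If most of their mass can be cut into bounded pieces which are far apart,
then the limit lives on a nuclear algebra, and the extension exists. If $G$ is
not exact, then some sequences of vectors cannot be cut in this way. We arrange
that these vectors must be spread evenly over large graphs inside $G$, and that
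the graphs meet their own translates in very small sets. The vector states then
have uniformly square-summable coefficients. So their limit is normal on the
group von Neumann algebra, and the extension exists for a different reason.

In Section~\ref{sec:graphs} we construct the graphs and the group. In
Section~\ref{sec:geometry} we prove that the two kinds of behaviour just
described are the only ones. Our main result is Theorem~\ref{thm:main}, which
applies to every Fell bundle over $G$ with finite-dimensional unit fibre. We
finish by recording what it says about $C^*_r(G)$ and about Fell bundles over
groupoids.

The earlier results known to us all point the other way. Kirchberg showed that a
locally reflexive algebra is exact if its bidual is weakly exact (see
\cite[Chapter 14]{BO}). A locally reflexive algebra with the weak expectation
property is nuclear \cite{EOR}. The closest result is Sako's theorem that a
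uniform Roe algebra is locally reflexive only if it is exact \cite{Sako}. Our
group is a graphical small cancellation group of the kind introduced by Gromov
\cite{Gro} and constructed by Osajda \cite{Osa}. We label its graphs by
Rosenfeld's counting method \cite{Ros}, as Esperet and Giocanti do in \cite{EG},
and its non-exactness comes from Willett's theorem \cite{Wil}. The idea of
cutting a measure into separated bounded pieces is the metric sparsification of
\cite{CTWY}. What is new is the use of graphs whose small subsets are almost
forests and whose self-intersections are small on average, together with the
resulting dichotomy for states.

\section{Background}\label{sec:background}

Throughout, $\odot$ is the algebraic and $\otimes$ the minimal tensor product.

As in \cite{SW}, our Fell bundles are saturated. Let $\B=(B_t)_{t\in G}$ be a
Fell bundle over a countable group $G$ whose unit fibre $B_e$ is nonzero and
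finite-dimensional. Each $B_t$ is a $B_e$--$B_e$-imprimitivity bimodule, so
$\dim B_t\le\dim B_e$. Let $\Tr$ be the trace on $B_e$ which is $1$ on minimal
projections. Then $\|b\|_2:=\Tr(b^*b)^{1/2}$ is a Hilbert-space norm on $B_t$,
and $\|b\|\le\|b\|_2$. The regular representation induced from the GNS
representation of $\Tr$ is faithful on $C^*_r(G;\B)$ \cite[\S4]{SW}. It acts on
\[
\HH=\bigoplus_{x\in G}\HH_x,\qquad \HH_x:=B_{x^{-1}},
\]
by
\begin{equation}\label{eq:regular}
(b\xi)(x)=b\,\xi(xt)\qquad\text{for $b\in B_t$.}
\end{equation}
Let $\Omega\in\HH_e$ be the identity of $B_e$. For a finite sum $a=\sum_t a_t$
with $a_t\in B_t$ we have $\|a\Omega\|^2=\sum_t\|a_t\|_2^2$. For $Y\subseteq G$
we write $1_Y$ for the projection onto $\bigoplus_{x\in Y}\HH_x$.

Let $A$ and $D$ be unital \cs-algebras. A representation of $D\otimes A$ is a
product $\pi_D\times\pi_A$ of commuting representations, and $\pi_A$ has a normal
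extension $\pi_A^{**}$ to $A^{**}$. We call the representation \emph{tame} if
$\pi_D\times\pi_A^{**}$ is bounded for the minimal norm on $D\odot A^{**}$. A
vector is \emph{tame} if the cyclic subrepresentation it generates is tame.
Subrepresentations and direct sums of tame representations are tame. The
characterisation of local reflexivity by property $C''$
\cite[Proposition 9.2.5]{BO} says that $A$ is locally reflexive if and only if,
for every $D$, the universal representation of $D\otimes A$ is tame. An element
of $D\odot A^{**}$ involves only finitely many elements of $D$, so it is enough
to consider separable unital $D$.

Let $S$ be a finite set. A \emph{labelling} of a graph gives each edge an
orientation and a letter of $S$, so that each path reads a word in $S^{\pm1}$. We
always require that distinct edges leaving a vertex read distinct elements of
$S^{\pm1}$. Paths are directed and do not backtrack. Let
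$\Theta_1,\Theta_2,\dots$ be finite connected labelled graphs with girths
$g_1<g_2<\cdots$, and write $|\Theta_n|$ for the number of vertices. We use the
small cancellation condition $C'(1/12)$ in the following form.
\begin{itemize}
\item[(C)] If two distinct paths, one in $\Theta_m$ and one in $\Theta_n$, read
the same word, then their length is less than $\min(g_m,g_n)/12$.
\end{itemize}
Let $G$ be the group generated by $S$ subject to the words read by all closed
paths in all the $\Theta_n$. Let $G_n$ be the group defined in the same way by
$\Theta_1,\dots,\Theta_n$. The Cayley graph $X$ of $G$ has an edge labelled $s$
from $x$ to $xs$. We write $\dist$ for its metric and $|x|$ for $\dist(e,x)$. A
\emph{relator of level $n$} is the image $c$ of a label-preserving map
$\Theta_n\to X$. We put $g(c):=g_n$ and $|c|:=|\Theta_n|$.

We need the following standard facts. Part (a) is \cite[Lemma 2.15]{GS}. Part
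(b) is Strebel's classification of bigons \cite[Theorem 43]{Str} applied to the
van Kampen diagrams of \cite{Gru}; see \cite[\S3]{ACGH}. For (c), see
\cite{Oll,Gru}.

\begin{thm}\label{thm:sc}
Suppose that \textup{(C)} holds.
\begin{enumerate}
\item Every label-preserving map $\Theta_n\to X$ is an isometric embedding, and
its image contains every geodesic between two of its vertices.
\item Let $\gamma$ and $\gamma'$ be distinct geodesics in $X$ with the same
endpoints and no other common vertex. Then there are decompositions
$\gamma=\alpha_1\cdots\alpha_k$ and $\gamma'=\alpha'_1\cdots\alpha'_k$, relators
$c_1,\dots,c_k$, and paths $r_0,\dots,r_k$ with $r_0$ and $r_k$ trivial, such
that $\alpha_jr_j(\alpha'_j)^{-1}r_{j-1}^{-1}$ is a simple cycle in $c_j$ and
both $r_{j-1}$ and $r_j$ are shorter than $g(c_j)/12$.
\item The group $G$ is torsion-free, and each $G_n$ is hyperbolic.
\end{enumerate}
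\end{thm}

We call the configuration in (b) a \emph{ladder}, with \emph{cells} $c_j$ and
\emph{rungs} $r_j$. Since $\alpha_j$ and $\alpha'_j$ are geodesics, each is at
most half of the cycle containing it. Hence
\begin{equation}\label{eq:arcs}
|\alpha_j|\ge g(c_j)/3\quad\text{and}\quad|\alpha'_j|\ge g(c_j)/3.
\end{equation}
A path lying in two distinct relators pulls back to two distinct paths which read
the same word. So (C) gives
\begin{equation}\label{eq:piece}
\text{if $c$ and $c'$ share a path of length at least
$\min(g(c),g(c'))/12$, then $c=c'$.}
\end{equation}

\section{Labelled graphs}\label{sec:graphs}

We begin with graphs of logarithmic girth in which small sets of vertices span
few edges.

\begin{lemma}\label{lem:graphs}
There are numbers $\delta_1,\delta_2,\ldots>0$, and finite connected bipartite
graphs $\Theta$ of arbitrarily large girth $g$, such that:
\begin{enumerate}
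\item all degrees lie between $3$ and $6$, and the edges have a proper colouring
with six colours;
\item $|\Theta|\le12^{3g}$; and
\item for every $j$, every set $W$ of at most $\delta_j|\Theta|$ vertices spans
at most $(1+1/j)|W|$ edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $\delta_j$ by $400(2\delta_j)^{1/j}=2^{-j-3}$. Take six independent
uniformly random perfect matchings between two sets of $\nu$ vertices, with $\nu$
large.

Let $W$ be a set of $k\le2\delta_j\nu$ vertices. At most $6k$ edges start in the
left half of $W$, and any $l$ of them all end in $W$ with probability at most
$(k/\nu)^l$. So the probability that some set of $k$ vertices spans more than
$(1+1/j)k$ edges is at most
\[
\binom{2\nu}{k}2^{6k}\Bigl(\frac k\nu\Bigr)^{(1+1/j)k}
\le\bigl(400(k/\nu)^{1/j}\bigr)^k\le2^{-(j+3)k}.
\]
The sum over all $j,k\ge1$ is at most $1/4$.

For $l\le\nu/2$, the expected number of cycles of length $l$ is at most
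$\nu^l6^l(\nu-l)^{-l}\le12^l$; here a double edge counts as a cycle. So with
probability at least $1/2$ there are at most $4\sqrt\nu$ cycles of length at most
$\frac12\log_{12}\nu$.

Fix an outcome with both good properties, and delete an edge from each of these
short cycles. More than $4\nu$ edges remain on $2\nu$ vertices. So repeatedly
deleting vertices of degree at most $2$ leaves a nonempty graph. Let $\Theta$ be
one of its components. The matchings colour its edges, its girth exceeds
$\frac12\log_{12}\nu$, and $|\Theta|\le2\nu$. This gives (a), (b) and (c).
\end{proof}

The graphs must grow quickly, at a rate which we now specify. Suppose that
labelled graphs $\Theta_1,\dots,\Theta_n$ satisfying (C) have been chosen, and
let $\Delta_n$ be the largest of their diameters. The hyperbolic group $G_n$ acts
amenably on its Gromov compactification (\cite{Ada}, \cite[Theorem 5.3.15]{BO}).
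So there are probability measures $\mu_n^z$ on $G_n$, all supported in one finite
set and depending continuously on the point $z$ of the compactification, such
that
\begin{equation}\label{eq:mu1}
\|s\mu_n^z-\mu_n^{sz}\|_1\le\frac1{2n}\qquad\text{for all $z$ and all
$s\in S^{\pm1}$.}
\end{equation}
Two sequences in $G_n$ which tend to infinity at bounded distance from one
another have the same limit points. So there is an integer $L_n\ge1$ such that,
for $z,z'\in G_n$ and the word length of $G_n$,
\begin{equation}\label{eq:mu2}
|z|\ge L_n\ \text{ and }\ |z^{-1}z'|\le4\Delta_n+1\quad\Longrightarrow\quad
\|\mu_n^z-\mu_n^{z'}\|_1\le\frac1{2n}.
\end{equation}

\begin{prop}\label{prop:label}
There are a finite set $S$ and labelled graphs $\Theta_1,\Theta_2,\dots$, each as
in Lemma~\ref{lem:graphs}, which satisfy \textup{(C)} and the following.
\begin{enumerate}
\item We have $g_1\ge12$ and $g_{n+1}\ge\max\bigl(g_n+12,\,12\cdot9^{L_n+n}\bigr)$.
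\item In $\Theta_n$ there are at most $|\Theta_n|^2$ ordered pairs of distinct
paths of positive length which read the same word.
\end{enumerate}
\end{prop}

\begin{proof}
Put $Q=6\cdot12^{36}$, $\beta=(20Q)^2$ and
$S=\{1,\dots,6\}\times\{1,\dots,2\beta\}$. Suppose that
$\Theta_1,\dots,\Theta_{n-1}$ have been labelled, and choose $\Theta_n$ with
girth as in (a). Orient its edges from left to right. The first coordinate of the
label of an edge is its colour, and it remains to choose the second.

Put $\ell_m=\lceil g_m/12\rceil$, so that $\ell_1<\dots<\ell_n$. By
Lemma~\ref{lem:graphs}(b) there are at most $Q^{\ell_m}$ paths of length $\ell_m$
in $\Theta_m$. At most $10^\ell$ paths of length $\ell$ pass through a given edge
of $\Theta_n$, and paths of length at most $\ell_n$ in $\Theta_n$ are simple.

Call a labelling of a set $F$ of edges of $\Theta_n$ \emph{admissible} if, for
each $m\le n$, no path of length $\ell_m$ in $F$ reads the same word as a
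different path in $\Theta_m$. When $m=n$ we consider only second paths which also
lie in $F$. Let $\LL(F)$ be the set of admissible labellings of $F$.

We first make an observation. Let $f_1\cdots f_k$ and $f'_1\cdots f'_k$ be
distinct paths in $\Theta_n$, with $1\le k\le\ell_n$, which read the same colours
with the same orientations. Since the colouring is proper, $f_i$ and $f'_i$ are
different edges for every $i$. So requiring the two paths to read the same word
divides their edges, of which there are at least $k$, into classes of size at
least two on which the label is constant. Choose a representative of each class.
The labels of the other edges, at least $k/2$ in number, are then determined by
those of the representatives. We may insist that any one given edge is not a
representative.

We claim that
\begin{equation}\label{eq:count}
|\LL(F\cup\{f\})|\ge\beta\,|\LL(F)|\qquad\text{for $f\notin F$,}
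\end{equation}
and we argue by induction on $|F|$. There are $2\beta|\LL(F)|$ extensions of
admissible labellings of $F$ to $F\cup\{f\}$. If one is not admissible, then for
some $m\le n$ a path of length $\ell_m$ through $f$ reads the same word as a
different path in $\Theta_m$. There are at most $(10Q)^{\ell_m}$ possible pairs
of paths. Given the pair, the labelling is determined by its restriction to the
complement of a fixed set of at least $\ell_m/2$ edges containing $f$. This is
clear if $m<n$, and follows from the observation if $m=n$. By the inductive
hypothesis there are at most $\beta^{1-\ell_m/2}|\LL(F)|$ such restrictions. So
the number of inadmissible extensions is at most
\[
\sum_{m\le n}(10Q)^{\ell_m}\beta^{1-\ell_m/2}|\LL(F)|
=\beta\,|\LL(F)|\sum_{m\le n}2^{-\ell_m}\le\beta\,|\LL(F)|.
\]
This proves \eqref{eq:count}. In particular $\Theta_n$ has admissible labellings,
and with any of them $\Theta_1,\dots,\Theta_n$ satisfy (C).

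Choose one uniformly at random. By the observation and \eqref{eq:count}, two
given distinct paths of length $k\le\ell_n$ read the same word with probability
at most $\beta^{-k/2}$. Longer paths never do. So the expected number of pairs in
(b) is at most $|\Theta_n|^2\sum_{k\ge1}36^k\beta^{-k/2}\le|\Theta_n|^2$, and
some admissible labelling satisfies (b).
\end{proof}

For the rest of the paper we fix these graphs and the group $G$ which they
define. Since the $\Theta_n$ are bipartite, so is $X$. Thus the lengths of
adjacent vertices of $X$ differ by exactly one.

We use Proposition~\ref{prop:label}(b) and Lemma~\ref{lem:graphs}(c) only through
the next two lemmas.

\begin{lemma}\label{lem:energy}
For a relator $c$ and $t\in G$, let $n_c(t)$ be the number of vertices $x\in c$
with $xt\in c$. Then $\sum_{t\in G}n_c(t)^2\le3|c|^2$.
\end{lemma}

\begin{proof}
The sum counts the quadruples $(x,y,x',y')$ of vertices of $c$ with
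$x^{-1}y=x'^{-1}y'$. There are $|c|^2$ with $x=x'$, and $|c|^2$ with $x=y$. For
any other quadruple, choose a geodesic from $x$ to $y$. Its left translate by
$x'x^{-1}$ is a geodesic from $x'$ to $y'$. By Theorem~\ref{thm:sc}(a) both lie
in $c$. They are distinct, they read the same word, and they determine the
quadruple. Now apply Proposition~\ref{prop:label}(b).
\end{proof}

\begin{lemma}\label{lem:sparse}
For every $\eta>0$ there are $\delta>0$ and $R$ with the following property. Let
$W$ be a set of at most $\delta|\Theta_n|$ vertices of some $\Theta_n$, and let
$m$ be a finite measure on $W$. Then there is $V\subseteq W$ with
$m(V)\le\eta\,m(W)$ such that each component of the subgraph spanned by
$W\setminus V$ has diameter at most $R$ in $\Theta_n$.
\end{lemma}

\begin{proof}
Choose $j\ge13/\eta$ and put $\delta=\delta_j$. By increasing $R$ we can ignore
the finitely many $n$ with $g_n\le j$.

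Consider a connected subgraph, with $v$ vertices in $W$, which contains a cycle.
It has between $v$ and $(1+1/j)v$ edges, and $v>j$. So a spanning tree omits at
most $v/j+1\le2v/j$ of its edges. Hence a maximal forest in any set $F$ of edges
spanned by $W$ omits at most $2|F|/j$ edges.

Give the edge $xy$ the weight $m(x)+m(y)$. The total weight of the edges spanned
by $W$ is at most $6m(W)$. Build a forest by going through these edges in order
of decreasing weight, and keeping those which do not close a cycle. For each $u$,
it contains a maximal forest in the set of edges of weight greater than $u$.
Integrating over $u$ shows that the omitted edges have total weight at most
$12m(W)/j$. Put their endpoints in $V$.

Now root each tree of the forest. For some residue class modulo $j$, the vertices
whose depth lies in that class have measure at most $m(W)/j$. Put these in $V$ as
well. Then $m(V)\le13m(W)/j$, and the remaining components have diameter at most
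$2j$.
\end{proof}

\section{The geometry of the group}\label{sec:geometry}

Relators overlap heavily: a vertex of $X$ lies in relators of every level. We
first pick out a part of each relator in such a way that the parts are far from
one another. We then use these parts to decompose measures on $G$.

\subsection{Tops of relators}

We parametrise geodesics by arc length, starting from $0$. Two geodesics from $x$
to $e$ can meet only at equal values of the parameter.

\begin{definition}
The \emph{top} of a relator $c$ is the set $T(c)$ of vertices $y$ for which some
geodesic $\gamma$ from $y$ to $e$ satisfies $\gamma[0,g(c)/4]\subseteq c$.
\end{definition}

\begin{lemma}\label{lem:steps}
Let $c$ be a relator, and put $g=g(c)$.
\begin{enumerate}
\item If $y\in T(c)$, then every geodesic $\gamma$ from $y$ to $e$ satisfies
$\gamma[0,g/6]\subseteq c$.
\item Let $\gamma$ be a geodesic from $x$ to $e$ with $\gamma[t,b]\subseteq c$,
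where $t\ge0$ and $2t+g/12\le b\le g/3$. If $x'$ is adjacent to $x$, then some
geodesic $\gamma'$ from $x'$ to $e$ satisfies $\gamma'[3t+1,b-1]\subseteq c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\gamma'$ be a geodesic from $y$ to $e$ with $\gamma'[0,g/4]\subseteq c$.
We may assume that $\gamma$ and $\gamma'$ first separate at a time $u<g/6$. From
there until they next meet they bound a ladder. By \eqref{eq:arcs}, its first
cell $c_1$ shares with $c$ a subpath of $\gamma'$ of length at least
$\min(g(c_1)/3,g/12)$. So $c_1=c$ by \eqref{eq:piece}, and then \eqref{eq:arcs}
gives $\gamma[u,u+g/3]\subseteq c$.

(b) If $|x'|=|x|+1$, put an edge in front of $\gamma$. If $x'=\gamma(1)$, remove
its first edge. Otherwise, take a geodesic from $x$ to $e$ through $x'$, and let
$u>0$ be the first time at which it meets $\gamma$ again. Let $\gamma''$ follow
it until time $u$ and follow $\gamma$ afterwards. It suffices to show that
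$\gamma''[3t,b]\subseteq c$. This is clear if $u\le2t$, so suppose that $u>2t$.

Consider the ladder bounded by $\gamma[0,u]$ and $\gamma''[0,u]$. Write its arcs
as $\alpha_j=\gamma[u_{j-1},u_j]$ and $\alpha'_j=\gamma''[u'_{j-1},u'_j]$, and
choose $j$ with $u_{j-1}\le2t<u_j$. If $u_j\ge b$, then $\alpha_j$ and
$\gamma[t,b]$ overlap in length at least $b-2t\ge g/12$. If $u_j<b$, then they
overlap in length
\[
\min(|\alpha_j|,u_j-t)\ge|\alpha_j|/2\ge g(c_j)/6.
\]
In both cases $c_j=c$ by \eqref{eq:piece}, so $\alpha'_j\subseteq c$. By
\eqref{eq:arcs} we have $u'_j\ge g/3\ge b$. If $j=1$ then $u'_{j-1}=0$. If $j>1$
then
\[
|r_{j-1}|<g(c_{j-1})/12\le|\alpha_{j-1}|/4\le t/2,
\]
and so $u'_{j-1}\le u_{j-1}+|r_{j-1}|\le3t$. Hence $\gamma''[3t,b]\subseteq c$.
\end{proof}

\begin{prop}\label{prop:separation}
Let $c$ and $c'$ be distinct relators, and let $k\ge0$ be an integer. If $g(c)$
and $g(c')$ are at least $12\cdot3^k$, then $\dist(T(c),T(c'))>k$. In particular,
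the tops of distinct relators are disjoint.
\end{prop}

\begin{proof}
Put $g=g(c)$ and $g'=g(c')$. Suppose that a path of length at most $k$ joins
$y\in T(c)$ to $y'\in T(c')$. Apply Lemma~\ref{lem:steps}(b) along the path,
using $t=(3^j-1)/2$ and $b=g/4-j$ at its $j$th vertex. The hypothesis holds
because $3^j+j\le g/6$ for $j\le k$. We obtain a geodesic $\gamma$ from $y'$ to
$e$ with $\gamma[3^k,g/6]\subseteq c$. By Lemma~\ref{lem:steps}(a), also
$\gamma[0,g'/6]\subseteq c'$. So $c$ and $c'$ share a path of length at least
$\min(g,g')/6-3^k\ge\min(g,g')/12$, which contradicts \eqref{eq:piece}.
\end{proof}

Let $T_n$ be the union of $\{e\}$ and the tops of all relators of level greater
than $n$. Away from $T_n$, the group $G$ behaves like the hyperbolic group $G_n$.

\begin{lemma}\label{lem:reiter}
Fix $n$, and let $O=\{x\in G:\dist(x,T_n)>L_n\}$. There are a constant $R$ and
probability measures $\zeta_x$ on $G$, for $x\in O$, such that $\zeta_x$ is
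supported within distance $R$ of $x$, and $\|\zeta_x-\zeta_{x'}\|_1\le1/n$
whenever $x,x'\in O$ are adjacent.
\end{lemma}

\begin{proof}
Write $L$, $\Delta$ and $\mu$ for $L_n$, $\Delta_n$ and $\mu_n$. For $x\in O$,
choose a geodesic $\gamma_x$ from $x$ to $e$. Let $z_x\in G_n$ be the element
represented by the word which $\gamma_x[0,L]$ reads. Since $G$ is a quotient of
$G_n$, this element has length $L$. Let $\zeta_x$ be the left translate by $x$ of
the image of $\mu^{z_x}$ in $G$. The condition on supports is clear.

Suppose that $x$ and $x'=xs$ lie in $O$, where $s\in S^{\pm1}$ and $|x'|=|x|+1$.
Let $\gamma=\gamma_{x'}$, and let $\gamma'$ be the edge from $x'$ to $x$ followed
by $\gamma_x$. These two geodesics bound a sequence of common edges and ladders.
If a cell has its arc on $\gamma$ starting before time $L$, then by
\eqref{eq:arcs} the start of that arc lies in the top of the cell. Since
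$x'\in O$, the cell has level at most $n$. So its arcs and rungs have length at
most $\Delta$.

Let $v\ge L$ be the first time at which $\gamma(v)$ is either a common vertex of
the two geodesics or the end of a rung. By the last paragraph, $v\le L+\Delta$,
and there is a path $r$ of length at most $\Delta$ from $\gamma(v)$ to some
$\gamma'(v')$ such that $\gamma[0,v]\,r\,\gamma'[0,v']^{-1}$ reads a word which
is trivial in $G_n$. Also $|v-v'|\le\Delta$. So the elements of $G_n$ read by
$\gamma[0,L]$ and $\gamma'[0,L]$ are within $4\Delta$ of each other. Since
$\gamma'[0,L+1]$ reads $s^{-1}z_x$, the distance from $z_{x'}$ to $s^{-1}z_x$ is
at most $4\Delta+1$. Now \eqref{eq:mu1} and \eqref{eq:mu2} give
$\|\mu^{z_{x'}}-s^{-1}\mu^{z_x}\|_1\le1/n$. Pushing forward to $G$ and
translating by $x'=xs$ gives the result.
\end{proof}

\subsection{Decomposing measures}

Put $\kappa=4|S|$. A probability measure $m$ on $G$ is \emph{moderate} if
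$m(xs)\le\kappa\,m(x)$ for all $x\in G$ and $s\in S^{\pm1}$. Write $\NN_k(V)$ for
the closed $k$-neighbourhood of $V$, and put $C_k=\sum_{|h|\le k}\kappa^{|h|}$.
For moderate $m$ we have
\begin{equation}\label{eq:moderate}
m(\NN_k(V))\le C_k\,m(V).
\end{equation}

The \emph{$k$-components} of a set $Y\subseteq G$ are the classes of the
equivalence relation on $Y$ generated by the pairs at distance at most $k$. We
say that $Y$ is \emph{$(k,R)$-scattered} if its $k$-components have diameter at
most $R$. This property passes to subsets.

\begin{definition}
Let $m$ be a moderate measure and let $K\ge1$. A vertex $x\in T(c)$ is
\emph{$K$-light} if $m(x)\le K\,m(T(c))/|c|$. We write $Z_{N,K}(m)$ for the set
of $K$-light vertices in the tops of the relators of level greater than $N$.
\end{definition}

At most $|c|/K$ vertices of $T(c)$ fail to be $K$-light. The next proposition
says that light vertices are the only obstruction to cutting a measure into
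bounded pieces.

\begin{prop}\label{prop:cut}
Let $k\ge1$ and $\epsilon>0$. There are constants $K$ and $C$ with the following
property. For each $N$ there is $R$ such that every moderate measure $m$ admits a
$(k,R)$-scattered set $Y$ with
\[
m(G\setminus Y)\le\epsilon+C\,m(Z_{N,K}(m)).
\]
\end{prop}

\begin{proof}
If $G\setminus V$ is $(1,R)$-scattered, then $G\setminus\NN_k(V)$ is
$(k,R)$-scattered. So by \eqref{eq:moderate} we may assume that $k=1$.

Choose $n$ with $(1+2|S|)/n\le\epsilon/2$, and put $\sigma=L_n+n$. Choose
$\eta>0$ with $\eta\,C_{2\sigma+1}C_{3\sigma+1}\le\epsilon/2$, and let $\delta$
and $R'$ be the constants which Lemma~\ref{lem:sparse} gives for $\eta$. Put
$K=7^{2\sigma+1}/\delta$ and $C=C_\sigma$. Since $Z_{N,K}(m)$ decreases with $N$,
we may assume that $N\ge n$. We remove four sets from $G$.

For some integer $\rho$ with $L_n<\rho\le\sigma$, the set
$V_1=\{x:\dist(x,T_n)=\rho\}$ has measure at most $1/n$. Once $V_1$ is removed,
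no edge joins the \emph{outer} vertices, with $\dist(x,T_n)>\rho$, to the
\emph{inner} vertices, with $\dist(x,T_n)<\rho$.

For the outer vertices we use the measures $\zeta_x$ of Lemma~\ref{lem:reiter}
and correlated sampling, as in \cite{KT}. Take a Poisson process on
$G\times[0,1]\times[0,\infty)$ whose intensity is the product of counting measure
and Lebesgue measures. Among its points $(z,u,t)$ with $u<\zeta_x(z)$, take the
one with least $t$, and call its first coordinate $z(x)$. Then $z(x)$ lies in the
support of $\zeta_x$. For adjacent outer vertices,
\[
\Pr\bigl(z(x)\ne z(x')\bigr)\le
1-\frac{\sum_z\min(\zeta_x(z),\zeta_{x'}(z))}{\sum_z\max(\zeta_x(z),\zeta_{x'}(z))}
\le\|\zeta_x-\zeta_{x'}\|_1\le\frac1n.
\]
Let $V_2$ be the set of outer vertices $x$ having an outer neighbour $x'$ with
$z(x')\ne z(x)$. For some outcome, $m(V_2)\le2|S|/n$. The function $z$ is
constant on each component of the remaining outer vertices. So these components
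have diameter bounded independently of $m$.

By Propositions \ref{prop:label}(a) and \ref{prop:separation}, the tops which
make up $T_n$ are more than $2\sigma$ apart. They are also at distance at least
$g_{n+1}/4>2\sigma$ from $e$. So each component of the inner vertices lies in
$\NN_\rho(e)$ or in a single $\NN_\rho(T(c))$. It has diameter at most
$\Delta_N+2\sigma$ unless it is of the second kind and $c$ has level greater
than~$N$.

Let $V_3=\NN_\rho(Z_{N,K}(m))$, so that $m(V_3)\le C\,m(Z_{N,K}(m))$. For a
relator $c$ of level greater than $N$, let $W(c)$ be the set of vertices of
$T(c)$ which are not $K$-light, and put $W'(c)=c\cap\NN_{2\rho+1}(W(c))$. Since
$c$ is isometrically embedded and has degree at most $6$, we have
$|W'(c)|\le7^{2\rho+1}|c|/K\le\delta|c|$. So Lemma~\ref{lem:sparse} gives
$V(c)\subseteq W'(c)$ such that the components of $W'(c)\setminus V(c)$ have
diameter at most $R'$ and
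\[
m(V(c))\le\eta\,m(W'(c))\le\eta\,C_{2\sigma+1}\,m(T(c)).
\]
Let $V_4=\bigcup_c\NN_{3\rho+1}(V(c))$. The tops are disjoint, so
$m(V_4)\le\epsilon/2$.

Consider a path $x_0,\dots,x_l$ in $\NN_\rho(T(c))$ which avoids $V_3\cup V_4$.
Each $x_i$ is within $\rho$ of some $w_i\in W(c)$. A geodesic from $w_i$ to
$w_{i+1}$ has length at most $2\rho+1$. By Theorem~\ref{thm:sc}(a) it lies in
$W'(c)$. It stays within $3\rho+1$ of $x_i$, so it avoids $V(c)$. Hence $w_0$ and
$w_l$ lie in the same component of $W'(c)\setminus V(c)$, and
$\dist(x_0,x_l)\le R'+2\sigma$.

So $Y=G\setminus(V_1\cup V_2\cup V_3\cup V_4)$ is $(1,R)$-scattered for some $R$
independent of $m$, and it satisfies the required estimate.
\end{proof}

\section{The local reflexivity theorem}\label{sec:main}

Throughout this section, $G$ is the group of Section~\ref{sec:graphs}, and $\B$
is a Fell bundle over $G$ whose unit fibre is nonzero and finite-dimensional. We
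represent $A:=C^*_r(G;\B)$ on $\HH$ as in \eqref{eq:regular}.

\begin{thm}\label{thm:main}
The reduced cross-sectional algebra $C^*_r(G;\B)$ is locally reflexive and is not
exact.
\end{thm}

\begin{remark}
The trivial line bundle gives $C^*_r(G)$, and the other line bundles give the
reduced twisted group algebras of $G$. The theorem does not extend to bundles
with commutative unit fibre: since $G$ is not exact, Sako's theorem \cite{Sako}
shows that $\ell^\infty(G)\rtimes_rG$ is not locally reflexive.
\end{remark}

The proof rests on two ways of recognising tame vectors. Let $D$ be a separable
unital \cs-algebra, represented faithfully and with infinite multiplicity on a
Hilbert space $\KK$. Fix a free ultrafilter $\UU$ on $\mathbf N$, and let
$\HH_\UU$ be the ultrapower of $\KK\otimes\HH$. We write $[\xi_i]$ for the class
of a bounded sequence. The algebra $D\otimes A$ acts on $\HH_\UU$.

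We regard $\xi\in\KK\otimes\HH$ as a function on $G$, with
$\xi(x)\in\KK\otimes\HH_x$. Let $a_h$ be the constant multiple of $\kappa^{-|h|}$
for which $\sum_{h\in G}a_h=1$. For a unit vector $\xi$, put
\begin{equation}\label{eq:mxi}
m_\xi(x)=\sum_{h\in G}a_h\|\xi(xh)\|^2.
\end{equation}
This is a moderate measure.

\begin{lemma}\label{lem:scattered}
Let $Y_1,Y_2,\dots$ be subsets of $G$. Suppose that for each $k$ there is $R$
such that every $Y_i$ is $(k,R)$-scattered. Then $[1_{Y_i}\xi_i]$ is tame for
every bounded sequence $(\xi_i)$.
\end{lemma}

\begin{proof}
Say that an operator $a$ on $\HH$ has propagation at most $k$ if
$1_{\{x\}}a1_{\{y\}}=0$ whenever $\dist(x,y)>k$. Let $U$ be the norm closure in
$\prod_iB(\HH)$ of the bounded sequences of uniformly bounded propagation. This
\cs-algebra contains $A$, as constant sequences, and the projection
$p=(1_{Y_i})_i$. It acts on $\HH_\UU$, where it commutes with $D$.

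Let $U_k\subseteq pUp$ consist of the bounded sequences whose $i$th term is block
diagonal with respect to the $k$-components of $Y_i$. The $U_k$ increase, and
their union is dense in $pUp$. Each $U_k$ is a product of matrix algebras of
bounded size, and so is nuclear. Hence $pUp$ is nuclear. It is a full corner in
the ideal $J=\overline{UpU}$, so $J$ is nuclear too.

The subspace $\overline{J\HH_\UU}$ is invariant under $D$ and $U$, and contains
$[1_{Y_i}\xi_i]$. Let $P$ be the von Neumann algebra generated by $J$ on this
subspace. Since $J$ is nuclear, $P$ is injective, and hence semidiscrete. So
multiplication is bounded for the minimal norm on $P'\odot P$
\cite{EL,Con}; see \cite[Theorem 3.8.5]{BO}. Now $D$ acts through $P'$. Since $J$
is an ideal which acts nondegenerately, $U$ acts through $P$, and therefore so do
$A$ and $A^{**}$. Thus the subrepresentation of $D\otimes A$ on
$\overline{J\HH_\UU}$ is tame.
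\end{proof}

\begin{lemma}\label{lem:light}
Let $\xi_1,\xi_2,\dots$ be unit vectors in $\KK\otimes\HH$, let $K\ge1$, and let
$N_i\to\infty$. Put $Z_i=Z_{N_i,K}(m_{\xi_i})$. Then $[1_{Z_ih}\xi_i]$ is tame
for every $h\in G$.
\end{lemma}

\begin{proof}
Write $m_i=m_{\xi_i}$ and $\eta_i=1_{Z_ih}\xi_i$. For each relator $c$ of level
greater than $N_i$, let $\eta_{i,c}$ be the restriction of $\eta_i$ to $T(c)h$.
The tops are disjoint, so $\eta_i$ is the orthogonal sum of the $\eta_{i,c}$.
Define normal positive functionals of norm at most one on $B(\KK\otimes\HH)$ by
\[
\psi_i(a)=\sum_c\langle a\eta_{i,c},\eta_{i,c}\rangle,
\]
and let $\psi=\lim_\UU\psi_i$ in the weak$^*$ topology.

Let $d\in D$ and $b\in B_t$. By Proposition~\ref{prop:separation}, for large $i$
the sets $T(c)h$ which occur are more than $|t|$ apart. Then
$\langle(d\otimes b)\eta_i,\eta_i\rangle=\psi_i(d\otimes b)$. So the vector
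$[\eta_i]$ implements the restriction of $\psi$ to $D\otimes A$.

Let $M=A''\subseteq B(\HH)$. We claim that $\psi$ is normal on $1\otimes M$. If
$x\in Z_i\cap T(c)$, then \eqref{eq:mxi} and the definition of a light vertex
give
\[
\|\xi_i(xh)\|^2\le\frac{m_i(x)}{a_h}\le\frac{K\,m_i(T(c))}{a_h|c|}.
\]
So by \eqref{eq:regular}, for $b\in B_t$ we have
\[
|\psi_i(1\otimes b)|\le\|b\|\sum_c\sum_{y\in G}\|\eta_{i,c}(y)\|\,\|\eta_{i,c}(yt)\|
\le\|b\|\,f_i(t),
\]
where
\[
f_i(t):=\frac K{a_h}\sum_c m_i(T(c))\,\frac{n_c(hth^{-1})}{|c|}.
\]
Since $\sum_cm_i(T(c))\le1$, Lemma~\ref{lem:energy} and the triangle inequality
give $\|f_i\|_{\ell^2(G)}\le\sqrt3K/a_h$. For a finite sum $a=\sum_ta_t'$ with
$a_t'\in B_t$, the Cauchy--Schwarz inequality and $\|a'_t\|\le\|a'_t\|_2$ now
give
\begin{equation}\label{eq:normal}
|\psi_i(1\otimes a)|\le\frac{\sqrt3K}{a_h}\,\|a\Omega\|.
\end{equation}
Each $\psi_i$ is normal, so \eqref{eq:normal} holds for all $a\in M$ by the
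Kaplansky density theorem. The constant does not depend on $i$, so $\psi$
satisfies the same inequality on $M$. Hence
$\psi(1\otimes a)=\langle a\Omega,\Omega'\rangle$ for some $\Omega'\in\HH$. This
proves the claim.

Let $\pi$ be the GNS representation of the restriction of $\psi$ to the minimal
tensor product $D\otimes M\subseteq B(\KK\otimes\HH)$. For $d\in D$ and
$a_0\in M$, the positive functional $a\mapsto\psi(d^*d\otimes a_0^*aa_0)$ on $M$
is dominated by the normal functional
$a\mapsto\|d\|^2\psi(1\otimes a_0^*aa_0)$. So $\pi$ is normal on $M$. The normal
extension of $\pi|_A$ is therefore the composition of $\pi|_M$ with the canonical
map $A^{**}\to M$. Since $D\otimes A^{**}\to D\otimes M$ is contractive, the
restriction of $\pi$ to $D\otimes A$ is tame. It contains the cyclic
representation generated by $[\eta_i]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $A$ is not locally reflexive. Then for some separable unital $D$,
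the universal representation of $D\otimes A$ is not tame. The orthogonal
complement of a maximal orthogonal family of tame subrepresentations is then
nonzero. A unit vector in it defines a state $\omega$ whose GNS representation
has no nonzero tame subrepresentation.

In any representation, a vector which implements $\omega$ is orthogonal to every
tame vector. Indeed, the orthogonal projection from one cyclic subspace to the
other is an intertwiner. If it were nonzero, its polar decomposition would give
equivalent nonzero subrepresentations.

The representation of $D\otimes A$ on $\KK\otimes\HH$ is faithful and has
infinite multiplicity, and $D\otimes A$ is separable. So $\omega$ is the weak$^*$
limit of the vector states given by a sequence of unit vectors $\xi_i$. Then
$[\xi_i]$ implements $\omega$, and the same is true for every subsequence. Write
$m_i=m_{\xi_i}$.

We claim that for every $K\ge1$,
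\begin{equation}\label{eq:nolight}
\lim_{N\to\infty}\ \limsup_{i\to\infty}\ m_i\bigl(Z_{N,K}(m_i)\bigr)=0.
\end{equation}
If not, then after passing to a subsequence there are $\theta>0$ and
$N_i\to\infty$ such that the sets $Z_i=Z_{N_i,K}(m_i)$ satisfy
$m_i(Z_i)\ge\theta$ for all $i$. By Lemma~\ref{lem:light}, $[\xi_i]$ is
orthogonal to $[1_{Z_ih}\xi_i]$. That is, $\lim_\UU\|1_{Z_ih}\xi_i\|^2=0$ for
every $h\in G$. Since $(a_h)$ is summable,
\[
\lim_\UU m_i(Z_i)=\lim_\UU\sum_ha_h\|1_{Z_ih}\xi_i\|^2=0.
\]
This contradiction proves \eqref{eq:nolight}.

Fix $k\ge1$, and apply Proposition~\ref{prop:cut} with $\epsilon=2^{-k-2}a_e$ to
obtain $K$ and $C$. By \eqref{eq:nolight} there is $N$ such that
$C\,m_i(Z_{N,K}(m_i))\le\epsilon$ for all but finitely many $i$. So there is
$R_k$ such that, for these $i$, some $(k,R_k)$-scattered set $Y_i^k$ satisfies
\[
m_i(G\setminus Y_i^k)\le2^{-k-1}a_e.
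\]
For the finitely many remaining $i$, let $Y_i^k$ be a finite set satisfying this
inequality, and increase $R_k$ accordingly.

Put $Y_i=\bigcap_kY_i^k$. These sets satisfy the hypothesis of
Lemma~\ref{lem:scattered}, so $[1_{Y_i}\xi_i]$ is tame. On the other hand,
\eqref{eq:mxi} gives
\[
\|1_{G\setminus Y_i}\xi_i\|^2\le m_i(G\setminus Y_i)/a_e\le1/2.
\]
So the inner product of $[\xi_i]$ with this tame vector is at least $1/2$. This
is a contradiction, and so $A$ is locally reflexive.

It remains to show that $A$ is not exact. By \cite{Wil}, a family of finite
connected graphs of bounded degree, with all degrees at least $3$ and girths
tending to infinity, does not have property~A uniformly. The $\Theta_n$ form such
a family, and they embed isometrically in $X$. So neither $G$ nor any subgroup
$H$ of finite index has property~A. By \cite{Oza}, $C^*_r(H)$ is not exact.

The imprimitivity bimodules $B_t$ define an action of $G$ on the finite spectrum
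of $B_e$. Let $p\in B_e$ be a minimal projection, and let $H$ be the stabiliser
of the corresponding point. For $t\in H$ the space $pB_tp$ is one-dimensional,
and is spanned by a unitary $u_t$ of $pAp$. We have
$u_su_t\in\mathbf Tu_{st}$. So $t\mapsto u_t\otimes\bar u_t$ is a unitary
representation of $H$ in $pAp\otimes\overline{pAp}$, where the bar denotes the
conjugate algebra. The state $a\mapsto\langle a\Omega,\Omega\rangle$ is faithful
on $pAp$, because the expectation of $A$ onto $B_e$ is faithful. Its product with
its conjugate is therefore faithful, and it vanishes on $u_t\otimes\bar u_t$ for
$t\ne e$. Hence these unitaries generate a copy of $C^*_r(H)$. Exactness passes
to conjugate algebras, minimal tensor products and subalgebras, so $A$ is not
exact.
\end{proof}

\section{Simple algebras and equivalent bundles}

We first record the case of the trivial line bundle.

\begin{cor}\label{cor:simple}
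There is a finitely generated torsion-free group $G$ such that $C^*_r(G)$ is
simple, has a unique tracial state, and is locally reflexive but not exact. In
particular, property $C''$ of Archbold and Batty implies neither property $C'$
nor property $C$.
\end{cor}

\begin{proof}
Take the group of Section~\ref{sec:graphs}, and apply
Theorems~\ref{thm:sc}(c) and~\ref{thm:main}. This group is not exact, so it is
not virtually cyclic. By \cite{GS} it is therefore acylindrically hyperbolic. An
acylindrically hyperbolic group with no nontrivial finite normal subgroup has a
simple reduced \cs-algebra with a unique tracial state \cite{DGO}. Properties $C$
and $C'$ are both equivalent to exactness \cite[Chapter 9]{BO}.
\end{proof}

The reduced equivalence theorem now gives examples over groupoids.

\begin{cor}\label{cor:equiv}
Let $\mathscr C$ be a separable Fell bundle over a second-countable locally
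compact Hausdorff groupoid $\mathcal G$ with a Haar system. Suppose that
$\mathscr C$ is equivalent, in the sense of \cite{MW}, to a bundle $\B$ as in
Theorem~\ref{thm:main}. Then $C^*_r(\mathcal G;\mathscr C)$ is locally reflexive
and is not exact.
\end{cor}

\begin{proof}
By \cite[Theorem 14]{SW}, $A':=C^*_r(\mathcal G;\mathscr C)$ is Morita equivalent
to $A:=C^*_r(G;\B)$. Both algebras are separable, so they are stably isomorphic
\cite{BGR}. Since $A$ is not exact, neither is $A'$.

Let $\mathbb K$ be the compact operators on $\ell^2$, and let
$p_k\in A\otimes\mathbb K$ be the identity of $M_k(A)$. The algebra $M_k(A)$ is
the reduced algebra of the bundle $\B\otimes M_k$, so it is locally reflexive by
Theorem~\ref{thm:main}. The completely positive contractions $x\mapsto p_kxp_k$
map $(A\otimes\mathbb K)^{**}$ into $M_k(A)^{**}$, and they converge point-weak$^*$
to the identity. Hence $A\otimes\mathbb K$ is locally reflexive. Local
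reflexivity passes to subalgebras \cite[\S9.2]{BO}, and $A'$ embeds in
$A'\otimes\mathbb K\cong A\otimes\mathbb K$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ada} S. Adams, \emph{Boundary amenability for word hyperbolic groups and
an application to smooth dynamics of simple groups}, Topology \textbf{33} (1994),
765--783.

\bibitem{AB} R. J. Archbold and C. J. K. Batty, \emph{$C^*$-tensor norms and
slice maps}, J. London Math. Soc. (2) \textbf{22} (1980), 127--138.

\bibitem{ACGH} G. N. Arzhantseva, C. H. Cashen, D. Gruber and D. Hume,
\emph{Negative curvature in graphical small cancellation groups}, Groups Geom.
Dyn. \textbf{13} (2019), 579--632.

\bibitem{BGR} L. G. Brown, P. Green and M. A. Rieffel, \emph{Stable isomorphism
and strong Morita equivalence of $C^*$-algebras}, Pacific J. Math. \textbf{71}
(1977), 349--363.

\bibitem{BO} N. P. Brown and N. Ozawa, \emph{$C^*$-algebras and
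finite-dimensional approximations}, Graduate Studies in Mathematics, vol.~88,
Amer. Math. Soc., Providence, RI, 2008.

\bibitem{CTWY} X. Chen, R. Tessera, X. Wang and G. Yu, \emph{Metric
sparsification and operator norm localization}, Adv. Math. \textbf{218} (2008),
1496--1511.

\bibitem{Con} A. Connes, \emph{Classification of injective factors}, Ann. of
Math. (2) \textbf{104} (1976), 73--115.

\bibitem{DGO} F. Dahmani, V. Guirardel and D. Osin, \emph{Hyperbolically embedded
subgroups and rotating families in groups acting on hyperbolic spaces}, Mem.
Amer. Math. Soc. \textbf{245} (2017), no.~1156.

\bibitem{EH} E. G. Effros and U. Haagerup, \emph{Lifting problems and local
reflexivity for $C^*$-algebras}, Duke Math. J. \textbf{52} (1985), 103--128.

\bibitem{EL} E. G. Effros and E. C. Lance, \emph{Tensor products of operator
algebras}, Adv. Math. \textbf{25} (1977), 1--34.

\bibitem{EOR} E. G. Effros, N. Ozawa and Z.-J. Ruan, \emph{On injectivity and
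nuclearity for operator spaces}, Duke Math. J. \textbf{110} (2001), 489--521.

\bibitem{EG} L. Esperet and U. Giocanti, \emph{Optimization in graphical small
cancellation theory}, Discrete Math. \textbf{347} (2024), 113842.

\bibitem{Gro} M. Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal.
\textbf{13} (2003), 73--146.

\bibitem{Gru} D. Gruber, \emph{Groups with graphical $C(6)$ and $C(7)$ small
cancellation presentations}, Trans. Amer. Math. Soc. \textbf{367} (2015),
2051--2078.

\bibitem{GS} D. Gruber and A. Sisto, \emph{Infinitely presented graphical small
cancellation groups are acylindrically hyperbolic}, Ann. Inst. Fourier (Grenoble)
\textbf{68} (2018), 2501--2552.

\bibitem{Kir1} E. Kirchberg, \emph{Commutants of unitaries in UHF algebras and
functorial properties of exactness}, J. Reine Angew. Math. \textbf{452} (1994),
39--77.

\bibitem{Kir2} E. Kirchberg, \emph{On subalgebras of the CAR-algebra}, J. Funct.
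Anal. \textbf{129} (1995), 35--63.

\bibitem{KT} J. Kleinberg and \'E. Tardos, \emph{Approximation algorithms for
classification problems with pairwise relationships: metric labeling and Markov
random fields}, J. ACM \textbf{49} (2002), 616--639.

\bibitem{MW} P. S. Muhly and D. P. Williams, \emph{Equivalence and disintegration
theorems for Fell bundles and their $C^*$-algebras}, Dissertationes Math.
\textbf{456} (2008), 1--57.

\bibitem{Oll} Y. Ollivier, \emph{On a small cancellation theorem of Gromov},
Bull. Belg. Math. Soc. Simon Stevin \textbf{13} (2006), 75--89.

\bibitem{Osa} D. Osajda, \emph{Small cancellation labellings of some infinite
graphs and applications}, Acta Math. \textbf{225} (2020), 159--191.

\bibitem{Oza} N. Ozawa, \emph{Amenable actions and exactness for discrete
groups}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{330} (2000), 691--695.

\bibitem{Pis} G. Pisier, \emph{Introduction to operator space theory}, London
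Math. Soc. Lecture Note Series, vol.~294, Cambridge Univ. Press, 2003.

\bibitem{Ros} M. Rosenfeld, \emph{Another approach to non-repetitive colorings of
graphs of bounded degree}, Electron. J. Combin. \textbf{27} (2020), Paper 3.43.

\bibitem{Sako} H. Sako, \emph{Finite-dimensional approximation properties for
uniform Roe algebras}, J. London Math. Soc. (2) \textbf{102} (2020), 623--644.

\bibitem{SW} A. Sims and D. P. Williams, \emph{An equivalence theorem for reduced
Fell bundle $C^*$-algebras}, New York J. Math. \textbf{19} (2013), 159--178.

\bibitem{Str} R. Strebel, \emph{Small cancellation groups}, appendix to Sur les
groupes hyperboliques d'apr\`es Mikhael Gromov, Progr. Math., vol.~83,
Birkh\"auser, Boston, 1990, pp.~227--273.

\bibitem{Wil} R. Willett, \emph{Property A and graphs with large girth}, J.
Topol. Anal. \textbf{3} (2011), 377--384.

\end{thebibliography}
\end{document}
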